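# Posterior Covariances and Marginal Likelihoods for Dependent Data from the Natural Exponential Family by Perturbed Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study posteriors that are products of $n$ exponential-family factors or linear constraints. They include the conditional conjugate multivariate distributions of Bradley, Holan and Wikle (2017), the posteriors of the usual latent Gaussian models, and uniform distributions on polytopes. For every design and data set, we compute the whole posterior covariance matrix, to any fixed relative accuracy, in $\tilde O(n^{2.372})$ arithmetic operations. This is the cost of inverting one matrix. We also compute the marginal likelihood to relative error $\epsilon$ in $\tilde O(n^{2.59}\epsilon^{-2})$ operations. Both bounds are polylogarithmic in the condition number, and the published bounds we know for either task are at least cubic. Our tool is a randomly perturbed convex program based on Parisi–Sourlas dimensional reduction. Its minimizer gives a posterior draw, its inverse Hessian gives a full-rank estimate of the covariance, and its expected value is the negative log marginal likelihood.

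## 1 Introduction

In a Gaussian linear model, one matrix inversion and factorization deliver independent posterior draws, the posterior covariance and the marginal likelihood. All three become difficult when the observations are counts or proportions. The analyst must then choose between a Markov chain and an approximation such as that of Rue et al. (2009).

Bradley et al. (2017) sought to make dependent exponential-family data as easy to handle as Gaussian data, and in particular to avoid computations of order $n^3$. Their conjugate multivariate (CM) prior has a posterior of a recognizable form, the conditional CM distribution. They leave its normalizing constant unevaluated. Their projection sampler, and the moment formulas in their Theorem 5, concern a marginal of an augmented model rather than the conditional distribution itself. Bradley and Clinch (2022) also obtain independent draws by enlarging the model.

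We keep the model unchanged and ask what its posterior summaries cost. We show that the covariance matrix costs $\tilde O(n^{2.372})$ operations and the marginal likelihood costs $\tilde O(n^{2.59}\epsilon^{-2})$. An empirical covariance matrix requires at least as many draws as there are parameters. Our covariance estimate requires only polylogarithmically many optimizations.

The strongest earlier guarantees concern convex bodies. Consider a polytope with $O(n)$ facets in dimension $n$. The volume algorithms of Lee and Vempala (2018) and Jia et al. (2026) take more than $n^4$ operations at the matrix multiplication exponent used here. Liu et al. (2026) estimate the covariance and the volume of a general body with $\tilde O(n^3)$ membership queries. Gu et al. (2026) produce one draw from a polytope in $\tilde O(n^{3.372})$ operations.

Our starting point is the dimensional reduction of Parisi and Sourlas (1979), made rigorous by Klein et al. (1984) and Albeverio et al. (2020). It says that a randomly forced elliptic equation in the plane has a Gibbs distribution as its one-point law. We prove the finite, quantitative version that we need. It is a convex counterpart of perturb-and-MAP (Papandreou and Yuille, 2011; Hazan and Jaakkola, 2012).

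Reading covariances from derivatives of an optimizer is the linear response idea (Giordano et al., 2018). Here a random Gaussian pseudo-observation makes those derivatives both bounded and nearly unbiased. For the marginal likelihood we apply multilevel Monte Carlo (Giles, 2008) to relaxations of the program. Ge et al. (2020) used multilevel Langevin sampling for smooth, strongly log-concave densities.

Section 2 develops the distribution theory, Section 3 states the algorithms and their costs, and Section 4 discusses limitations. All proofs are in the appendices.

## 2 Distribution Theory for Perturbed Convex Programs

### 2.1 The Conditional CM Distribution

For $\beta\in\mathbb R^r$ with $r\le n$, consider the density $e^{-T}/\mathcal Z$, where

$$T(\beta)=\sum_{i=1}^nT_i(h_i'\beta),\qquad T_i(s)=\kappa_i\psi_i(s-o_i)-\alpha_is. \tag{1}$$

Each $\psi_i$ is one of $-\log(-s)$, $\log(1+e^s)$, $e^s$ and $s^2$, or is the constraint that equals $0$ for $s\le0$ and $+\infty$ otherwise. The factors represent both the data and the prior. With the hyperparameters fixed, $\mathcal Z$ is the marginal likelihood up to a known constant.

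We assume that a number $R\ge n/\epsilon$ is given such that:

- $1/R\le\kappa_i,|h_i|\le R$ and $|\alpha_i|,|o_i|\le R$;
- $|T_i(h_i'\beta)|\le R$ whenever $|\beta|\le1/R$;
- $T(\beta)\ge|\beta|/R-R$ for all $\beta$.

These conditions say quantitatively that the density is proper and that the origin is interior to its support. The notation $\tilde O$ hides powers of $\log R$, and $C$ denotes an absolute constant that may change between uses.

Appendix A.i reduces (1) to the following form, with $m=d=n+r$ and with $R$ replaced by a power of itself. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$, and let

$$K=\{x: A_ix\in K_i,\ i=1,\dots,m\}. \tag{2}$$

Each $A_i$ has one or two orthonormal rows. Each $K_i$ is a convex body described by $\tilde O(1)$ polynomials of degree $\tilde O(1)$. The sets $K$ and $K_i$ lie within distance $R$ of the origin, and $K$ contains a known ball with center $x_0$ and radius $1/R$. The posterior becomes $\Pi=\gamma(\cdot\mid K)$, with mean $\bar x$ and covariance $\Sigma$. The normalizing constant becomes $\gamma(K)$.

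### 2.2 The Perturbed Program

Fix an integer $k$, put $\ell=8k^2$, and let $\mathbb T=\mathbb R^2/\ell\mathbb Z^2$. This torus is auxiliary and is unrelated to the locations of the data. Write $\langle\cdot\rangle$ for the average over $\mathbb T$. Let $e_j$ be the real Fourier basis, with $\langle e_j^2\rangle=1$ and frequencies $p_j\in(2\pi/\ell)\mathbb Z^2$.

Let $\mathcal P$ be the span of the $J=O(k^4)$ basis functions with $|p_j|\le1$. We identify an element $\phi$ of $\mathcal P$ or $\mathcal P^d$ with its coefficient vector, so that $\sup_z|\phi(z)|\le\sqrt J|\phi|$. Define

$$P=(1-\Delta)^k,\qquad\|\phi\|_P^2=\langle\phi'P\phi\rangle,\qquad w_j^2=4\pi k\ell^{-2}(1+|p_j|^2)^{-k-1}.$$

Let $W=\sum_{|p_j|\le1}w_je_jg_j$, where the $g_j$ are independent $N(0,I_d)$ vectors. For a convex function $U$ on $K$, set

$$F_{K,U}(g)=\min\Big\{\tfrac12\|\phi-W\|_P^2+\langle U(\phi)\rangle:\ \phi\in\mathcal P^d,\ \phi(z)\in K\text{ for all }z\Big\}. \tag{3}$$

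The minimizer $\phi$ is a stationary random field.

*Theorem 1: There is a constant $C$ with the following property. Let $R\ge\max(d,C)$ and $k=\lceil C\log R\rceil$. Let $K$ be any convex body that contains a ball of radius $1/R$ and lies within distance $R$ of the origin. Let $U$ be convex and $R$-Lipschitz on $K$. Then*

$$\Big|E\,F_{K,U}+\log\int_Ke^{-U}d\gamma\Big|\le1/R,$$

*and the law of $\phi(0)$ is within 1-Wasserstein distance $1/R$ of the law proportional to $1_Ke^{-U}\gamma$.*

We call an error *negligible* if, for any prescribed constant $a$, it can be made at most $R^{-a}$. From now on, $k$ is chosen by applying Theorem 1 with a large fixed power of $R$. Its errors are then negligible, and $J=\tilde O(1)$.

### 2.3 Covariances from Inverse Hessians

Suppose that $\Sigma\preceq S$ for a known matrix $S$. Draw $X\sim\Pi$ and form the pseudo-observation $\xi=X+(\tau S)^{1/2}Z$, with $Z\sim N(0,I_d)$. Conditioning on $\xi$ corresponds to

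$$U(x)=\tfrac12(x-\xi)'(\tau S)^{-1}(x-\xi). \tag{4}$$

The matrix $(\partial\langle\phi\rangle/\partial\xi)\,\tau S$ is a block of the inverse Hessian of (3), once the constraints are smoothed. It lies between $0$ and $\tau S$. We will show that its expectation is $E\,\mathrm{cov}(X\mid\xi)$, up to a negligible error. This expectation is close to $\Sigma$ already when $\tau$ is of order $\log d$. A few such matrices therefore suffice to improve the upper bound $S$.

### 2.4 Properties of Relaxed Programs

Suppose that $\frac12\Sigma\preceq\hat\Sigma\preceq2\Sigma$, and write $|x|_*^2=x'\hat\Sigma^{-1}x$. Transform each pair $(A_i,K_i)$ so that $A_i\hat\Sigma A_i'=I$. Let $\mathcal K_i$ be the convex set of trigonometric polynomials, with components in $\mathcal P$, that take all their values in $K_i$.

Choose a center $\hat x$ and a number $\mu\in(0,1]$, and put $q(x)=\frac12|x-\hat x|_*^2$. For $\rho\ge1$, define

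$$F_\rho(g)=\min_{\phi\in\mathcal P^d}\Big\{\tfrac12\|\phi-W\|_P^2+\mu\langle q(\phi)\rangle+\frac\rho2\sum_i\mathrm{dist}(A_i\phi,\mathcal K_i)^2\Big\}. \tag{5}$$

Also put $F_\infty=F_{K,\mu q}$ and $F=F_{K,0}$. Denote the three minimizers by $\phi_\rho$, $\phi_\infty$ and $\phi$. They are computed from the same $g$. Let $\|v\|_\mu^2=\|v\|_P^2+\mu\langle|v|_*^2\rangle$.

*Theorem 2: Let $D=1+\mu^2m+\mu|\hat x-\bar x|_*^2$, and suppose that $|\hat x|\le R^{O(1)}$. Then*

*(i) $E\|\phi-\phi_\infty\|_\mu^2=O(D)$;*

*(ii) $E\|\phi_\rho-\phi_\infty\|_\mu^2=\tilde O\{(m+D^2)/\rho\}$.*

*The same bounds hold for $\mathrm{var}(F-F_\infty)$ and $\mathrm{var}(F_\rho-F_\infty)$, respectively.*

Program (5) can be solved in about $\sqrt{\rho/\mu}$ sweeps through the constraints. With a good center, $\mu=\rho^{-1/2}$ and $\sqrt m\le\rho\le m$, a budget of $\rho^{3/4}$ sweeps therefore leaves a residual variance of about $m/\rho$.

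## 3 Computational Results

We count operations on real numbers. Elementary functions and uniform or Gaussian draws have unit cost.

### 3.1 Posterior Draws and Covariances

*Theorem 3: Fix $\theta\in(0,1)$. In $\tilde O(n^{2.372})$ operations one can produce a draw whose law is within 1-Wasserstein distance $1/R$ of the posterior (1). At the same cost one can compute a matrix $\hat\Sigma_\beta$ such that, with probability at least $1-1/R$,*

$$(1-\theta)\,\mathrm{cov}(\beta)\preceq\hat\Sigma_\beta\preceq(1+\theta)\,\mathrm{cov}(\beta).$$

The result gives the posterior variances of all linear combinations simultaneously. For a polytope, it gives a linear map under which the uniform distribution has nearly identity covariance.

### 3.2 The Marginal Likelihood

*Theorem 4: In $\tilde O(n^{2.59}\epsilon^{-2})$ operations one can compute $\hat{\mathcal Z}$ such that $|\log\hat{\mathcal Z}-\log\mathcal Z|\le\epsilon$ with probability at least $3/4$. In particular, this bound holds for the volume of a polytope with $n$ facets, given polynomially bounded inner and outer radii.*

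Let $b=\lceil m^{0.216}\rceil$. Let $\rho_*$ be the largest power of two not exceeding $m/b$, and let $\mu=\rho_*^{-1/2}$. Suppose that $H$ is a statistic of the program $F$, and that $H_\rho$ is the same statistic of $F_\rho$. Its multilevel estimator is

$$\mathrm{ave}_m(H_1)+\sum_{\rho=2,4,\dots,\rho_*}\mathrm{ave}_{\lceil m/\rho\rceil}(H_\rho-H_{\rho/2})+\mathrm{ave}_b(H-H_{\rho_*}), \tag{6}$$

where $\mathrm{ave}_N$ is an average over $N$ fresh draws of $g$. The expectation of (6) is $EH$.

**Pseudo-Code: Estimation of $-\log\gamma(K)$**

1. Compute $\hat\Sigma$ as in Theorem 3 and rescale the constraints.
2. Let $\hat x$ be the average of $b$ independent copies of $\phi(0)$.
3. Evaluate (6) for $H=\langle\phi\rangle$, and replace $\hat x$ by the result.
4. Evaluate (6) for $H=F$, using $\{F_1(g)+F_1(-g)\}/2$ in the first average.
5. Return the mean of $\tilde O(\epsilon^{-2})$ repetitions of Step 4.

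## 4 Discussion

For posterior covariances, non-Gaussian data cost no polynomial factor beyond matrix inversion at the exponent $2.372$. For marginal likelihoods we fall short of that goal: our exponent is $2.59$, and whether one determinant's worth of work suffices remains open. We use only refereed bounds for matrix multiplication, and not the recently announced exponent $9/4$ (OpenAI, 2026).

The results have other limits. They condition on the hyperparameters, since an unknown random-effects covariance generally destroys log-concavity. Theorem 3 does not locate the mean within constant Mahalanobis distance, which some definitions of isotropic rounding require. We do not analyze bit complexity. Finally, the logarithmic factors are large, and we make no claim of practical speed.

## Appendix A: Additional Details on the Model

### A.i Reduction to a Truncated Gaussian

The assumptions give $\mathcal Z\ge\exp(-R^{O(1)})$ and $\int e^{-T/2}\le\exp(R^{O(1)})$. Hence $\Omega=\{T\le R^C\}$ carries all but negligible mass. On $\Omega$ we have $|\beta|\le R^{O(1)}$. Convexity gives $T_i\ge-R-2R^2|\beta|$, so every $|T_i|$ is at most $R^{O(1)}$ there.

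Convexity also gives $T((1-s)\beta)\le T(\beta)+sR^{O(1)}$. Thus $(1-s)\Omega$ carries all but negligible mass for a suitable $s=R^{-O(1)}$. We may therefore bound each $|\beta_j|$ by $R^{O(1)}$ and restrict the argument of each $\psi_i$ to an interval of length $R^{O(1)}$. This interval ends at $O(\log R)$ for $e^s$, and at $-R^{-O(1)}$ for $-\log(-s)$.

For $e^s$ and $\log(1+e^s)$, the second derivative is negligible outside $O(\log R)$ unit subintervals. For $-\log(-s)$, use $O(\log R)$ dyadic subintervals. On each subinterval, analyticity gives a positive polynomial of degree $O(\log R)$ that approximates $\psi_i''$ with negligible relative error. Integrating twice gives a convex piecewise polynomial $\tilde T_i$ negligibly far from $T_i$.

Next write $e^{-\tilde T_i}=\int_{t_i\ge\tilde T_i}e^{-t_i}dt_i$ and truncate at $t_i\le R^{O(1)}$. The integral becomes $\int_{K_0}e^{-c'x}dx$, where $x=(\beta,t)$ and $K_0$ has the form (2). For $K=c/s+sK_0$,

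$$\gamma(K)=(2\pi)^{-d/2}s^de^{-|c|^2/(2s^2)}\int_{K_0}e^{-c'x-s^2|x|^2/2}dx.$$

Taking $s=R^{-O(1)}$ small completes the reduction.

The changes in $\log\mathcal Z$ and in the law of $\beta$, in total variation and Wasserstein distance, are negligible. Both laws are log-concave. Their variances in each direction therefore have a ratio that tends to one, uniformly, as the total variation error tends to zero (Cule and Samworth, 2010).

We also need $\Sigma\succeq R^{-O(1)}I$. Let $s=1/(CR^2)$ and $|y-x_0|\le1/R$. The map $x\mapsto(1-s)x+sy$ sends $\Pi$ to a measure bounded by $2\Pi$. Averaging over $y=x_0\pm v/R$ gives $v'\Sigma v\ge s^2/(2R^2)$ for every unit vector $v$.

### A.ii Results Quoted from the Literature

**(F1)** The support of a log-concave law contains the ellipsoid $\{\bar x+\Sigma^{1/2}v:|v|\le1\}$ (see Liu et al., 2026, Section 2).

**(F2)** A log-concave vector $X$ with covariance at most $I_d$ has Poincaré constant $C_P\le C\log(2d)$ (Klartag, 2023). For $\xi=X+\sqrt\tau Z$, one has $\mathrm{var}\,E\{f(X)\mid\xi\}\le(1+\tau/C_P)^{-1}\mathrm{var}f(X)$ (Chen et al., 2022).

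**(F3)** Let $e^{-V}$ be a centered density on a convex body, where $V$ is convex and smooth with bounded derivatives. There is a smooth convex function $\psi$ on $\mathbb R^d$, with bounded Hessian, whose gradient is a diffeomorphism carrying $e^{-\psi}$ to $e^{-V}$ (Klartag, 2014).

**(F4)** For a convex body $\mathcal K\subset\mathbb R^N$ with support function $\sigma$, the function $\Lambda(y)=\log\int_{\mathcal K}e^{y's}ds$ is self-concordant (Bubeck and Eldan, 2019). It satisfies $y'\nabla^2\Lambda(y)y\le N$ (Fradelizi et al., 2016) and $\sigma(y)-y'\nabla\Lambda(y)\le N$ (Kalai and Vempala, 2006).

**(F5)** For $b\le s$, an $s\times s$ matrix can be multiplied by an $s\times b$ matrix in $O(\mathsf M(s,b))$ operations, where

$$\mathsf M(s,b)=s^{2.001}+s^{1.842}b^{0.53}.$$

This follows by tensoring algorithms of exponent below $2.372$ at $b=s$ (Alman et al., 2025) and below $2.001$ at $b=s^{0.3}$ (Le Gall, 2012).

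**(F6)** Membership in $\mathcal K_i$ is a sentence in four real variables, the sines and cosines of the two angles. It is decidable in $\tilde O(1)$ operations (Renegar, 1992). The body $\mathcal K_i$ has dimension at most $2J$ and polynomially bounded inner and outer radii. Hence, with negligible error and in $\tilde O(1)$ operations, one can project onto it (Grötschel et al., 1988). At the same cost one can sample the density proportional to $e^{y's}$ on it, for $|y|\le R^{O(1)}$ (Lovász and Vempala, 2006).

## Appendix B: Proofs

### Proof of Theorem 1

Let $\tilde W=\sum_jw_je_jg_j$, where the sum now includes all frequencies. For a convex Lipschitz function $V$, let

$$M=\min_{v\in H^k(\mathbb T)^d}\ \tfrac12\|v\|_P^2+\langle V(\tilde W+v)\rangle,$$

and put $\chi=\tilde W+v$ at the minimum.

Until the end of Step 2, assume that $V$ has bounded derivatives of every positive order. Then $P(\chi-\tilde W)+\nabla V(\chi)=0$. Define

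$$\mathcal H=P+\nabla^2V(\chi(z)),\qquad\dot P=k(1-\Delta)^{k-1}.$$

By the implicit function theorem, $\chi$ depends smoothly on $\tilde W\in C(\mathbb T)^d$, with derivative $\mathcal H^{-1}P$.

**Step 1: covariance equals response.** Let $f_1$ and $f_2$ be smooth, with derivatives of at most exponential growth and with $\nabla f_2$ bounded. Put

$$\delta=C\ell^2e^{-k},\qquad\mathsf N=E|\nabla f_1(\chi(0))|\,\sup|\nabla f_2|.$$

We claim that

$$\Big|\mathrm{cov}\{f_1(\chi(0)),f_2(\chi(0))\}-E\,\nabla f_1(\chi(0))'[\mathcal H^{-1}\nabla f_2(\chi)](0)\Big|\le\delta\mathsf N. \tag{B.1}$$

Extend the coefficients of $\mathcal H$ periodically, and let $G(z,w)$ be its Green kernel on the plane. We bound $G$ by the method of Combes and Thomas (1973). The norm $\|v\|_k^2=\int_{\mathbb R^2}v'Pv$ dominates the supremum norm.

Let $\zeta\in\mathbb C^2$ with $|\zeta|\le1/(4k)$. Conjugation by $e^{\zeta\cdot z}$ changes the symbol $1+|p|^2$ by a relative amount at most $|\zeta|+|\zeta|^2$. It thus changes the symbols of $P$ and $\dot P$ by relative amounts at most $1/2$. It does not change $\nabla^2V\succeq0$. The conjugated operator is therefore coercive with constant $1/2$. Lax–Milgram and analytic continuation from imaginary $\zeta$ give

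$$\|e^{\zeta\cdot(\,\cdot\,-w)}G(\cdot,w)a\|_k\le2|a|.$$

Consequently, for any kernels $G$, $G_1$, $G_2$ of this kind,

$$\|G(z,0)\|\le2e^{-|z|/(4k)},\qquad\|(G_1\dot PG_2)(z,0)\|\le6ke^{-|z|/(4k)}. \tag{B.2}$$

The corresponding kernels on $\mathbb T$ are the periodizations of these.

Put $A=f_1(\chi(z))$, $B=f_2(\chi(0))$ and $c(z)=\mathrm{cov}(A,B)$. Let

$$a=G_{\mathbb T}(\cdot,z)\nabla f_1(\chi(z)),\qquad b=G_{\mathbb T}(\cdot,0)\nabla f_2(\chi(0)).$$

Write $P_j$ and $\dot P_j$ for the eigenvalues on $e_j$. Then $\partial A/\partial g_j=w_jP_j\int e_ja$, and $\ell^2w_j^2P_j^2=4\pi\dot P_j$. Hence

$$\nabla_gA\cdot\nabla_gB=4\pi\int_{\mathbb T}a'\dot Pb.$$

The Gaussian covariance formula writes $c(z)$ as an average of such products at correlated inputs. By (B.2), $|c(z)|\le\delta\mathsf N$ when $|z|=\ell/2$.

Let $\partial$ denote the derivative in the coordinate $z_1$, and write $\partial e_j=\sum_i\Omega_{ij}e_i$. The matrix $\Omega$ is antisymmetric and connects only modes with equal weights. Translation equivariance gives

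$$\partial A=\sum_{i,j}\Omega_{ij}\,g_j'\,\partial A/\partial g_i.$$

This series converges absolutely because $\sum|p_j|w_j<\infty$. Multiply by $B$ and integrate by parts in $g_j$. The second derivatives of $A$ cancel by antisymmetry, leaving

$$\partial c(z)=4\pi E\int_{\mathbb T}a'\dot P\,\partial b.$$

On the plane, $[\mathcal H,z_1]=-2\dot P\partial$. Applying this identity to $G(\cdot,0)$ gives $(G\dot P\partial G)(z,0)=-\frac12z_1G(z,0)$. The same argument applies to $z_2$. With

$$\mathsf r(z)=E\,\nabla f_1(\chi(z))'G(z,0)\nabla f_2(\chi(0)),$$

periodization yields

$$\nabla c(z)=-2\pi\sum_{u\in\ell\mathbb Z^2}(z+u)\,\mathsf r(z+u).$$

Integrate this equation against $-z/(2\pi|z|^2)$ over $|z|<\ell/2$. The left side becomes $c(0)$ minus the average of $c$ on the boundary circle. The term $u=0$ becomes $\int_{|z|<\ell/2}\mathsf r$. By (B.2), the other terms and $\int_{|z|>\ell/2}|\mathsf r|$ are $O(\delta\mathsf N)$. By stationarity, $\int_{\mathbb R^2}\mathsf r$ is the second term in (B.1). This proves (B.1), after enlarging $C$.

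**Step 2: interpolation.** Let $V$ and $f$ be $N$-Lipschitz, with $f$ as smooth as $V$. Let $\chi_t$ and $M_t$ correspond to the potential $tV$. Then

$$\partial_t\chi_t=-\mathcal H_t^{-1}\nabla V(\chi_t),\qquad\partial_tEM_t=EV(\chi_t(0)).$$

Apply (B.1) with $f_1=e^{f-(1-t)V}$ and $f_2=V$. Since $|\nabla f_1|\le2Nf_1$,

$$\big|\partial_t\log Ef_1(\chi_t(0))-\partial_tEM_t\big|\le2\delta N^2.$$

At $t=0$, (B.1) with linear functions in one dimension shows that $\tilde W(0)\sim N(0,s^2I)$ with $|s^2-1|\le\delta$. Replacing $s$ by one changes $\log Ee^{(f-V)(sZ)}$ by at most $C\delta N(N+\sqrt d)$. Indeed, integration by parts bounds the mean of $|Z|$ under each tilted law by $C(N+\sqrt d)$. Integrating over $t\in[0,1]$ now gives

$$\Big|EM+\log\int e^{f-V}d\gamma-\log Ee^{f(\chi(0))}\Big|\le C\delta(N^2+d). \tag{B.3}$$

Mollification extends (B.3) to all $N$-Lipschitz $f$ and all convex $N$-Lipschitz $V$.

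**Step 3: constraints and truncation.** We may assume that $\min_KU=0$. Let $N$ be a large fixed power of $R$, take $2^{k/2}\ge N^2$, and set

$$V(x)=\min_{y\in K}\{U(y)+N|x-y|\}.$$

Then $V=U$ on $K$, and $V\ge U\circ\mathrm{proj}_K+(N-R)\,\mathrm{dist}(\cdot,K)$.

Let $x_0$ be the center of the inner ball. Put $K^{(s)}=x_0+(1+s)(K-x_0)$ and $I(s)=\int_{K^{(s)}}e^{-U\circ\mathrm{proj}_K}d\gamma$. A change of variables gives $I(s)\le e^{5R^2s}I(0)$. Points outside $K^{(s)}$ are at distance at least $s/R$ from $K$. With $a=(N-R)/R$, it follows that

$$I(0)\le\int e^{-V}d\gamma\le\int_0^\infty ae^{-as}I(s)\,ds\le(1+CR^3/N)I(0). \tag{B.4}$$

Write $O^*(u)$ for a random quantity whose $L^p$ norm, for each fixed $p$, is at most $C_p(Rk)^Cu$. Here $C$ does not depend on $N$. Since $P_j\ge2^k$ outside $\mathcal P$,

$$\|\tilde W-W\|_\infty=O^*(N^{-2}).$$

Let $\mathcal E(\eta)=\frac12\|\eta-W\|_P^2+\langle V(\eta)\rangle$ for $\eta\in\mathcal P^d$. We have $F_{K,U}\le\mathcal E(x_0)=O^*(1)$. The competitor $v=\phi-W$ gives $M\le F_{K,U}+O^*(N^{-1})$.

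Conversely, let $\bar\chi$ be the projection of $\chi$ onto $\mathcal P^d$. Since $\|\chi-\tilde W\|_P=O^*(1)$, Cauchy–Schwarz on the high frequencies gives $\|\chi-\bar\chi\|_\infty=O^*(N^{-2})$. Thus $\mathcal E(\bar\chi)\le M+O^*(N^{-1})$.

The function $\mathrm{dist}(\bar\chi(z),K)$ has average $O^*(N^{-1})$ and Lipschitz constant $O^*(1)$. Because $\mathbb T$ is two-dimensional, its maximum $u$ is $O^*(N^{-1/3})$. The field $\eta=x_0+(\bar\chi-x_0)/(1+Ru)$ takes values in $K$, and convexity gives

$$\mathcal E(\eta)\le\mathcal E(\bar\chi)+Ru\,\mathcal E(x_0)\le M+O^*(N^{-1/3}).$$

Hence $|F_{K,U}-M|=O^*(N^{-1/3})$. Strong convexity gives $\|\eta-\phi\|_P=O^*(N^{-1/6})$, and so $|\phi(0)-\chi(0)|=O^*(N^{-1/6})$.

The first assertion follows from (B.4) and (B.3) with $f=0$. For the second, also apply (B.3) with $e^f=2R+f_0$, where $f_0$ is 1-Lipschitz and $|f_0|\le R$. Kantorovich duality completes the proof. ∎

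### Proof of Theorem 2

Each optimal value is a Moreau envelope in $W$ for the norm $\|\cdot\|_P$. Its gradient is $W$ minus the minimizer, and that gradient is 1-Lipschitz. Also $w_j^2P_j\le1$. Any two programs therefore satisfy

$$|\nabla_g(F^{(1)}-F^{(2)})|\le\|\phi^{(1)}-\phi^{(2)}\|_P. \tag{B.5}$$

The variance bounds follow from (i) and (ii) by the Gaussian Poincaré inequality.

Let $\nu\propto e^{-\mu q}\Pi$, and define

$$\mathcal J=\mathrm{KL}(\nu\|\Pi)+\mathrm{KL}(\Pi\|\nu)=\mu(E_\Pi q-E_\nu q).$$

We first show that $\mathcal J\le CD$. This is a thin-shell estimate, close in spirit to the result of Kook and Vempala (2026). In Steps 1 and 2, use coordinates in which $|\cdot|_*$ is Euclidean and $\bar x=0$. Write $\Pi=e^{-V}$, so that $\Sigma\preceq2I$.

**Step 1: a positive Stein kernel.** Take $\psi$ from (F3) and put $H=\nabla^2\psi$. This is the Stein kernel of Fathi (2019). We claim that $E\|H\|_{HS}^2\le8d$ under $e^{-\psi}$. The argument is not ours: we recall it from the work on the sharp thin-shell inequality (Chen and Klartag, 2026), and include it for completeness.

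The operator $\mathcal L=H^{ij}\partial_{ij}-V_j(\nabla\psi)\partial_j$ is symmetric for $e^{-\psi}$, with energy $\Gamma(f)=\nabla f'H^{-1}\nabla f$. Differentiating $\log\det H=V(\nabla\psi)-\psi$ twice gives

$$\mathcal LH=-H+H(\nabla^2V)H+\mathsf Q,\qquad\mathsf Q_{ij}=\mathrm{tr}(H^{-1}\partial_iH\,H^{-1}\partial_jH).$$

Let $\Gamma(H)=\sum_{i,j}\Gamma(H_{ij})$. In an eigenbasis of $H$, the symmetry of $\psi_{ijl}$ and the inequality $\lambda_i^2+\lambda_j^2\ge2\lambda_i\lambda_j$ give

$$\mathrm{tr}(H\mathsf Q)=\sum\frac{\psi_{ijl}^2\lambda_l^2}{\lambda_i\lambda_j\lambda_l}\ge\sum\frac{\psi_{ijl}^2}{\lambda_l}=\Gamma(H).$$

Thus $\frac12\mathcal L\|H\|_{HS}^2\ge2\Gamma(H)-\|H\|_{HS}^2$.

To integrate this inequality, use the cutoff $u(\psi/s)$, where $u$ is smooth, equals one on $(-\infty,1]$ and vanishes on $[2,\infty)$. Since $\mathcal L\psi$ is bounded, integration by parts gives $E\Gamma(u(\psi/s))=O(1/s)$. Multiply by the square of the cutoff, integrate, and use the boundedness of $H$. Letting $s\to\infty$ gives $2E\Gamma(H)\le E\|H\|_{HS}^2$.

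Since $EH=\Sigma$, the Brascamp–Lieb inequality gives $E\|H\|_{HS}^2-\|\Sigma\|_{HS}^2\le E\Gamma(H)$. Hence $E\|H\|_{HS}^2\le2\|\Sigma\|_{HS}^2\le8d$.

**Step 2: transport.** Let $S$ be the Brenier map from $\Pi$ to $\nu$, and put $S_t=(1-t)\,\mathrm{id}+tS$. The change-of-variables formula of McCann (1997) gives

$$\mathrm{KL}(S_{t\#}\Pi\|\Pi)=E\{V(S_t)-V-\log\det\nabla S_t\}\ge0.$$

Use the convexity of $V$, divide by $t$, and let $t\downarrow0$. This gives $E\{V(S)-V\}\ge E\,\mathrm{tr}(\nabla S-I)$. Substituting at $t=1$, as in Cordero-Erausquin (2002), we obtain

$$\mathcal J\ge E\{\mathrm{tr}(\nabla S-I)-\log\det\nabla S\}\ge\tfrac12E\|(I-\nabla S)_+\|_{HS}^2.$$

Regard $H$ as a function of $x=\nabla\psi$. Integration by parts gives $E\,x'S(x)=E\,\mathrm{tr}(H\nabla S)$ for smooth $S$. For the Brenier map, mollification and Fatou's lemma give the same relation with "$\ge$". Since $H\succeq0$,

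$$E\,x'(x-S)\le E\,\mathrm{tr}\{H(I-\nabla S)_+\}\le4\sqrt{d\mathcal J}.$$

Moreover,

$$q(x)-q(S)=(x-\hat x)'(x-S)-\tfrac12|x-S|^2\le x'(x-S)+\tfrac12|\hat x|^2.$$

Therefore $\mathcal J\le4\mu\sqrt{d\mathcal J}+\mu|\hat x|^2/2$, which implies $\mathcal J\le CD$.

**Step 3: proof of (i).** The optimality of $\phi$ and strong convexity at $\phi_\infty$ give

$$\|\phi-\phi_\infty\|_\mu^2\le2\mu\langle q(\phi)-q(\phi_\infty)\rangle.$$

By stationarity and Theorem 1, the right side has expectation $2\mathcal J$ up to a negligible error.

**Step 4: proof of (ii).** Let $\mathcal E$ be the objective of $F_\infty$, and let $\sigma_i$ be the support function of $\mathcal K_i$. The constant field $x_0$ is strictly feasible. There are therefore Lagrange multipliers $Y_i$ such that

$$\mathcal E(\eta)\ge F_\infty+\sum_i\{\sigma_i(Y_i)-Y_i'A_i\eta\}\quad\text{for all }\eta\in\mathcal P^d. \tag{B.6}$$

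The $i$th summand is at least $-|Y_i|\,\mathrm{dist}(A_i\eta,\mathcal K_i)$. Completing the square and using strong convexity gives

$$\tfrac12\|\phi_\rho-\phi_\infty\|_\mu^2\le F_\infty-F_\rho\le|Y|^2/(2\rho). \tag{B.7}$$

It remains to show that $E|Y|^2=\tilde O(m+D^2)$. For a nonempty set $\mathcal I$ of constraints, let

$$K_{\mathcal I}=\{x\in K:\ |A_i(x-\bar x)|_\infty\le1/4\text{ for }i\in\mathcal I\},\qquad D_{\mathcal I}=F_{K_{\mathcal I},\mu q}-F_\infty.$$

By (F1), $K_i$ contains the ball of radius $1/\sqrt2$ about $A_i\bar x$. Suppose that $\eta$ takes values in $K_{\mathcal I}$ and $i\in\mathcal I$. Then $\mathcal K_i$ contains the ball of radius $1/(3\sqrt J)$ about $A_i\eta$. The summands of (B.6) with $i\notin\mathcal I$ are nonnegative, so

$$\sum_{i\in\mathcal I}|Y_i|\le3\sqrt J\,D_{\mathcal I}. \tag{B.8}$$

Let $A_{\mathcal I}$ stack the $A_i$ with $i\in\mathcal I$. By Prékopa's theorem, $u\mapsto\log\nu(|A_{\mathcal I}x-u|_\infty\le1/4)$ is concave. Apply Jensen's inequality at $u=A_{\mathcal I}X$, with $X\sim\Pi$. Partition the range of $A_{\mathcal I}$ by a grid of mesh $1/4$, and let $\Pi_c$ and $\nu_c$ be the cell probabilities. The box about $A_{\mathcal I}X$ contains its cell, so

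$$\log\nu(K_{\mathcal I})\ge\sum_c\Pi_c\log\nu_c\ge\sum_c\Pi_c\log\Pi_c-\mathcal J\ge-C|\mathcal I|-\mathcal J.$$

The last step uses subadditivity of entropy and the fact that each coordinate has variance at most two. By (F1), $K_{\mathcal I}$ contains a ball of radius $R^{-O(1)}$. Theorem 1 now gives $ED_{\mathcal I}\le C(|\mathcal I|+D)$.

By (B.5) and strong convexity, $|\nabla D_{\mathcal I}|^2\le2D_{\mathcal I}$. Thus $\sqrt{D_{\mathcal I}}$ is a 1-Lipschitz function of $g$. Gaussian concentration and a union bound over at most $m^j$ sets give

$$E\max_{|\mathcal I|=j}D_{\mathcal I}^2\le C(j\log m+D)^2.$$

By (B.8), the $j$th largest $|Y_i|$ has second moment at most $CJ(\log m+D/j)^2$. Summing over $j$ proves (ii). ∎

### Proof of Theorem 3

By Appendix A.i, it suffices to treat $\Pi$. A draw is obtained from Theorem 1 and Lemma 1 of Appendix C. Throughout, Gaussian inputs have norm at most $R^{O(1)}$ outside events of exponentially small probability. These events contribute negligibly to all expectations below.

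We may assume that $\theta\le1/20$. Suppose that $\Sigma\preceq S\preceq2R^2I$, and take $\tau=C\theta^{-1}\log(2d)$ in Section 2.3. Applying (F2) to linear functions of $S^{-1/2}X$ gives

$$(1-\theta)\Sigma\preceq E\,\mathrm{cov}(X\mid\xi)\preceq\Sigma.$$

Apply Lemma 1 to (3), with $U$ as in (4) and a fresh $g$. Let $\tilde\phi$ be the smooth approximate minimizer from that lemma. Let $G_0$ be the block of its Jacobian that belongs to the constant Fourier mode. Then

$$\partial\langle\tilde\phi\rangle/\partial\xi=G_0(\tau S)^{-1},\qquad0\preceq G_0\preceq\tau S.$$

Similarly, $\partial E(X\mid\xi)/\partial\xi=\mathrm{cov}(X\mid\xi)(\tau S)^{-1}$. Gaussian integration by parts in $Z$ therefore gives

$$EG_0=E\{\langle\tilde\phi\rangle(\xi-X)'\},\qquad E\,\mathrm{cov}(X\mid\xi)=E\{E(X\mid\xi)(\xi-X)'\}.$$

By Theorem 1, the two right sides differ negligibly. Replacing $X$ by a computed draw also has a negligible effect on the first, because $\tilde\phi$ is $R^{O(1)}$-Lipschitz in $\xi$. Since $S\succeq\Sigma\succeq R^{-O(1)}I$, these errors lie between $-\theta S$ and $\theta S$.

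By the matrix Hoeffding inequality (Tropp, 2012), an average of $C\tau^2\theta^{-2}\log R$ independent copies of $G_0$ is within $\pm\theta S$ of its mean, except with negligible probability. Lemma 1 computes each copy to relative error $\theta$. The computed average $\hat G$ thus satisfies $-5\theta S\preceq\hat G-\Sigma\preceq5\theta S$. Setting $S^+=\hat G+5\theta S$ gives

$$\Sigma\preceq S^+\preceq\Sigma+10\theta S.$$

Start from $S=R^2I$. After $O(\log R)$ rounds, $\Sigma\preceq S\preceq(1+C\theta)\Sigma$. We have made $\tilde O(1)$ calls to Lemma 1. Rescaling $\theta$ completes the proof. ∎

### Proof of Theorem 4

Up to constants, $\rho_*=m^{0.784}$, $\mu=m^{-0.392}$ and $\mu^2m=b$. Each use of Markov's inequality below is made with failure probability $1/100$.

After Step 2 of the pseudo-code, $|\hat x-\bar x|_*^2=O(m/b)$. Hence $D=O(\mu m/b)=O(m^{0.392})$, and $D^2=O(m)$.

In Step 3, use $|\langle v\rangle|_*^2\le\|v\|_\mu^2/\mu$. By Theorem 2, each average in (6) except the last has mean squared error $\tilde O(1/\mu)$ in the norm $|\cdot|_*$. The last has mean squared error $\tilde O(m/b^2)$. The new center therefore satisfies $|\hat x-\bar x|_*^2=\tilde O(m^{0.568})$. For this center, $D=\tilde O(b)$.

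In Step 4, the gradient of $\{F_1(g)+F_1(-g)\}/2$ has norm at most $|g|$. Its variance is thus at most $dJ$. By Theorem 2,

$$\mathrm{var}(F_\rho-F_{\rho/2})=\tilde O(m/\rho),\qquad\mathrm{var}(F-F_{\rho_*})=\tilde O(b).$$

Hence (6) has variance $\tilde O(1)$. By Theorem 1, its mean is $-\log\gamma(K)$ up to a negligible error. Chebyshev's inequality gives the asserted accuracy in Step 5.

It remains to bound the cost of one evaluation of (6). The $b$ unrelaxed programs cost $\tilde O(bm^{2.372})=\tilde O(m^{2.588})$ by Lemma 1. All programs at level $\rho$ share one matrix $Q$ in (C.2). Its diagonal blocks are bounded by $\rho^{-1}+\mu^{-1}$, because $A_i\hat\Sigma A_i'=I$. By Lemma 2, the cost of this level is, up to logarithmic factors,

$$\sqrt{\rho/\mu}\ \mathsf M(m,m/\rho)=O\{m^{0.196}(m^{2.001}\rho^{1/2}+m^{2.372}\rho^{-0.03})\}=O(m^{2.589}).$$

There are $O(\log m)$ levels. ∎

## Appendix C: The Optimization Algorithms

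Up to an explicit constant, every program that we solve has the form

$$\min_\phi\ \tfrac12\phi'\mathcal A\phi-a'\phi+\frac\rho2\sum_i\mathrm{dist}(A_i\phi,\mathcal K_i)^2, \tag{C.1}$$

where $\mathcal A\succeq I$ and all inputs have size $R^{O(1)}$. This includes hard constraints. Indeed, (B.6) at $\eta=x_0$ bounds their multipliers by $R^{O(1)}$. The argument for (B.7) then permits a finite $\rho=R^{O(1)}$ with negligible error.

Let $A$ stack the $A_i$. The dual problem is

$$\min_Y\ \mathcal D(Y)=\tfrac12Y'QY-c'Y+\sum_i\sigma_i(Y_i), \tag{C.2}$$

where $Q=\rho^{-1}I+A\mathcal A^{-1}A'$ and $c=A\mathcal A^{-1}a$. The primal solution is $\phi=\mathcal A^{-1}(a-A'Y)$. Forming $Q$ costs $\tilde O(m^{2.372})$.

In this appendix, "solve" allows negligible error and negligible failure probability. We may assume that $m$ is large.

### C.i One Program and Its Jacobian

*Lemma 1: There is a smooth map $a\mapsto\tilde\phi(a)$ whose Jacobian $G$ satisfies $0\preceq G\preceq\mathcal A^{-1}$. For $|a|\le R^{O(1)}$, it is negligibly far from the minimizer of (C.1). For fixed $\theta$, one can solve (C.1) and compute $G$ to spectral relative error $\theta$ in $\tilde O(m^{2.372})$ operations.*

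**Proof.** We adapt the robust interior-point method of Cohen et al. (2019) and Lee et al. (2019), with the update schedule of Lee and Vempala (2021). Barrier derivatives are estimated by sampling, as in Abernethy and Hazan (2016).

*The path.* Let $\Lambda=\sum_i\Lambda_i$, where $\Lambda_i$ is the function in (F4) for $\mathcal K_i$. Define $Y_t$ by

$$QY_t-c+\nabla\Lambda(tY_t)=0.$$

By (F4), $\mathcal D(Y_t)-\min\mathcal D\le2mJ/t$. Take $\tilde\phi=\mathcal A^{-1}(a-A'Y_t)$ at a large fixed $t=R^{O(1)}$. Differentiation gives

$$G=\big[\mathcal A+A'\{\rho^{-1}I+t\nabla^2\Lambda(tY_t)\}^{-1}A\big]^{-1}. \tag{C.3}$$

*One step.* At a pair $(Y,t)$, define

$$H_i=\nabla^2\Lambda_i(tY_i),\qquad r_i=(QY-c)_i+\nabla\Lambda_i(tY_i),\qquad z_i=|r_i|_{H_i^{-1}}.$$

Fix a small constant $c_1$. Take $\lambda\ge3c_1^{-1}\log m$ and $\eta=c_1/\lambda$. We maintain $\Psi=\sum_ie^{\lambda z_i}\le m^3$, which implies $z_i\le c_1$.

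For each block we store three estimates. The matrix $M_i$ approximates $tH_i$ to relative error $\eta$. The vector $\bar r_i$ approximates $r_i$ within $\eta$ in the $H_i^{-1}$ norm. The number $\bar z_i$ approximates $z_i$ within $\eta$. Since $\nabla\Lambda_i$ and $H_i$ are the mean and covariance of a log-concave law, refreshing a block costs $\tilde O(\eta^{-2})$ by (F6).

Set $u_i=e^{\lambda\bar z_i}$ if $\bar z_i\ge1/\lambda$, and $u_i=0$ otherwise. Let $\bar u=u/\max(|u|,1)$ and $v_i=-\eta\bar u_i\bar r_i/\bar z_i$. With $M=\mathrm{diag}(M_i)$, add $\Delta=(M+Q)^{-1}v$ to $Y$. Then multiply $t$ by a factor in $[1,\,1+c_1\eta/\sqrt{mJ}]$.

Because $Q\succeq0$, we have $|\Delta|_M^2+|Q\Delta|_{M^{-1}}^2\le|v|_{M^{-1}}^2$. The block lengths

$$l_i=|t\Delta_i|_{H_i}+|(Q\Delta)_i|_{H_i^{-1}}+\eta/\sqrt m$$

therefore satisfy $\sum l_i^2\le C\eta^2$.

By (F4), the new residual is $r_i+v_i$ up to an error of norm $Cc_1l_i$. The local norm changes by a factor $1+O(l_i)$. Moreover,

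$$r_i+v_i=(1-\eta\bar u_i/\bar z_i)\,r_i+(\eta\bar u_i/\bar z_i)(r_i-\bar r_i),$$

which has norm at most $z_i-\eta\bar u_i/2$. Hence

$$z_i^+\le z_i-\eta\bar u_i/2+Cc_1l_i.$$

Put $p_i=e^{\lambda z_i}$. Then $p'\bar u\ge|p|/4-C\sqrt m$ and $|p|\ge\Psi/\sqrt m$. Expanding the exponential and applying Cauchy–Schwarz gives, for small $c_1$,

$$\Psi^+\le\Big(1-\frac{c_1}{10\sqrt m}\Big)\Psi+Cc_1\sqrt m. \tag{C.4}$$

Thus a bound $\Psi\le Cm$ is preserved. It is also reached from $\Psi\le m^3$ within $\tilde O(\sqrt m)$ steps.

*The phases.* Start with $\lambda=3c_1^{-1}\log m$. Let $s_i$ estimate the centroid of $\mathcal K_i$ to accuracy $\eta$. Take $Y=Q^{-1}(c-s)$ and a sufficiently small $t=R^{-O(1)}$, so that $\Psi\le2m$. The final value of $t$ is reached in $\tilde O(\sqrt m)$ steps.

Now hold $t$ fixed. Double $\lambda$, which at most squares $\Psi$. Refresh every block, and use (C.4) to restore $\Psi\le Cm$. After $O(\log m)$ such phases, $\lambda=\tilde O(\sqrt m)$ and $|z|\le\theta/C$.

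The number $|z|$ bounds the Newton decrement of the self-concordant function $y\mapsto y'Qy/(2t)-c'y+\Lambda(y)$ at $y=tY$. Consequently $|Y-Y_t|^2\le\rho/t$, and $M$ approximates $t\nabla^2\Lambda(tY_t)$ to relative error $\theta/2$. Formula (C.3) then gives $G$.

*The cost.* Whenever the step number is divisible by $2^j$, refresh the blocks whose total length over the last $2^j$ steps exceeds $\eta/(C\log R)$. Lengths are measured, within a constant factor, using the stored matrices. By the triangle inequality in $\ell_2$, there are $\tilde O(4^j)$ such blocks.

The time since a block's last refresh splits into $O(\log R)$ dyadic intervals, none of which triggered a refresh. Its stored estimates therefore remain valid, provided each refresh is made to accuracy $\eta/2$. There are $\tilde O(m)$ refreshes in all, at total cost $\tilde O(m^2)$.

Group the steps into epochs whose length is a power of two near $m^{0.15}$. At the start of each epoch, store $(M+Q)^{-1}$ and its product with the vector $(u_i\bar r_i/\bar z_i)_i$. Only $\tilde O(m^{0.3})$ blocks change within an epoch. The Woodbury formula therefore gives $\Delta$, and $Q\Delta=v-M\Delta$, in $\tilde O(m^{1.3})$ operations per step.

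At the end of an epoch, let $2^j$ be the largest power of two dividing the step number. By Woodbury and (F5), updating the stored inverse and product costs $\tilde O\{m^{2.372}\min(1,4^j/m)^{0.53}\}$. Each $j$ occurs $\tilde O(\sqrt m/2^j)$ times. Since $0.53>1/2$, the total is $\tilde O(m^{2.372})$. ∎

### C.ii Many Relaxed Programs at Once

*Lemma 2: Suppose that $Q$ is given and that its diagonal blocks satisfy $Q_{ii}\preceq LI$. Then $b\le m$ instances of (C.2), differing only in $c$, can be solved in $\tilde O\{\sqrt{L\rho}\ \mathsf M(m,b)\}$ operations.*

**Proof.** We use the acceleration scheme of Lin et al. (2015). The envelope

$$Y^0\mapsto\min_Y\big\{\mathcal D(Y)+\tfrac L2|Y-Y^0|^2\big\}$$

has the same minimizer as $\mathcal D$. It is $L$-smooth and $(2\rho)^{-1}$-strongly convex. Accelerated gradient descent minimizes it in $\tilde O(\sqrt{L\rho})$ steps, and tolerates negligible gradient errors (Schmidt et al., 2011). Each gradient requires one inner minimization.

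The inner objective $f$ has an $L$-strongly convex quadratic part whose diagonal blocks are at most $2LI$. Take a proximal step of size $1/(2L)$ in a uniformly random block. The expected new value is at most

$$(1-1/m)f(Y)+\frac1m\min_\Delta\big\{f(Y+\Delta)+\tfrac L2|\Delta|^2\big\}.$$

Choosing $\Delta$ halfway to the minimizer shows that the expected gap contracts by $1-1/(2m)$. Errors in the proximal steps enter this inequality additively. Hence $\tilde O(m)$ steps suffice. Given $(QY)_i$, each step costs $\tilde O(1)$ by (F6).

Use the same random sequence of blocks $i_1,i_2,\dots$ for all $b$ instances. At the start of each run of $m$ steps, compute $QY$ for every instance. Step $t$ then needs the correction $\sum_{u<t}Q_{i_ti_u}\Delta_u$, where $\Delta_u$ is the update made at step $u$.

Compute these corrections recursively. Perform the first half of the steps, add their contribution to the second half by one matrix product, and then perform the second half. At recursion length $s$ there are $m/s$ products, each of dimensions $s\times s\times b$ up to factors of $J$.

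For $s\ge b$, their total cost is $\tilde O\{(m/s)\mathsf M(s,b)\}$. For $s<b$, it is $\tilde O(mb\,s^{0.372})$. Both are $\tilde O\{\mathsf M(m,b)\}$, as is the cost $\tilde O(mb)$ of the proximal steps. ∎

## References

- Abernethy, J. and Hazan, E. (2016). Faster convex optimization: simulated annealing with an efficient universal barrier. *ICML*.
- Albeverio, S., De Vecchi, F. and Gubinelli, M. (2020). Elliptic stochastic quantization. *Ann. Probab.*
- Alman, J., Duan, R., Vassilevska Williams, V., Xu, Y., Xu, Z. and Zhou, R. (2025). More asymmetry yields faster matrix multiplication. *SODA*.
- Bradley, J. and Clinch, M. (2022). Generating independent replicates directly from the posterior distribution for a class of spatial latent Gaussian process models. arXiv:2203.10028.
- Bradley, J., Holan, S. and Wikle, C. (2017). Bayesian hierarchical models with conjugate full-conditional distributions for dependent data from the natural exponential family. arXiv:1701.07506.
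- Bubeck, S. and Eldan, R. (2019). The entropic barrier. *Math. Oper. Res.*
- Chen, Y., Chewi, S., Salim, A. and Wibisono, A. (2022). Improved analysis for a proximal algorithm for sampling. *COLT*.
- Chen, Y. and Klartag, B. (2026). Digesting the proof of the sharp thin-shell inequality. Preprint.
- Cohen, M., Lee, Y. T. and Song, Z. (2019). Solving linear programs in the current matrix multiplication time. *STOC*.
- Combes, J. and Thomas, L. (1973). Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.*
- Cordero-Erausquin, D. (2002). Some applications of mass transport to Gaussian-type inequalities. *Arch. Ration. Mech. Anal.*
- Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electron. J. Stat.*
- Fathi, M. (2019). Stein kernels and moment maps. *Ann. Probab.*
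- Fradelizi, M., Madiman, M. and Wang, L. (2016). Optimal concentration of information content for log-concave densities. *High Dimensional Probability VII*.
- Ge, R., Lee, H. and Lu, J. (2020). Estimating normalizing constants for log-concave distributions. *STOC*.
- Giles, M. (2008). Multilevel Monte Carlo path simulation. *Oper. Res.*
- Giordano, R., Broderick, T. and Jordan, M. (2018). Covariances, robustness, and variational Bayes. *JMLR*.
- Grötschel, M., Lovász, L. and Schrijver, A. (1988). *Geometric Algorithms and Combinatorial Optimization*. Springer.
- Gu, A., Shi, B., Tian, K. and Yang, H. (2026). Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
- Hazan, T. and Jaakkola, T. (2012). On the partition function and random maximum a-posteriori perturbations. *ICML*.
- Jia, H., Laddha, A., Lee, Y. T. and Vempala, S. (2026). Reducing isotropy and volume to KLS. arXiv:2008.02146.
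- Kalai, A. and Vempala, S. (2006). Simulated annealing for convex optimization. *Math. Oper. Res.*
- Klartag, B. (2014). Logarithmically-concave moment measures I. *Geometric Aspects of Functional Analysis*.
- Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inven. Anal.*
- Klein, A., Landau, L. and Perez, J. (1984). Supersymmetry and the Parisi–Sourlas dimensional reduction: a rigorous proof. *Comm. Math. Phys.*
- Kook, Y. and Vempala, S. (2026). Thin-shell stability of Gaussian cooling. arXiv:2609.15884.
- Le Gall, F. (2012). Faster algorithms for rectangular matrix multiplication. *FOCS*.
- Lee, Y. T., Song, Z. and Zhang, Q. (2019). Solving empirical risk minimization in the current matrix multiplication time. *COLT*.
- Lee, Y. T. and Vempala, S. (2018). Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. *STOC*.
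- Lee, Y. T. and Vempala, S. (2021). Tutorial on the robust interior point method. Preprint.
- Lin, H., Mairal, J. and Harchaoui, Z. (2015). A universal catalyst for first-order optimization. *NeurIPS*.
- Liu, Y. P., Peng, R., Stepin, A. and Tang, C. (2026). Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
- Lovász, L. and Vempala, S. (2006). Fast algorithms for logconcave functions. *FOCS*.
- McCann, R. (1997). A convexity principle for interacting gases. *Adv. Math.*
- OpenAI (2026). An upper bound of 9/4 for the matrix multiplication exponent. Preprint.
- Papandreou, G. and Yuille, A. (2011). Perturb-and-MAP random fields. *ICCV*.
- Parisi, G. and Sourlas, N. (1979). Random magnetic fields, supersymmetry, and negative dimensions. *Phys. Rev. Lett.*
- Renegar, J. (1992). On the computational complexity and geometry of the first-order theory of the reals. *J. Symbolic Comput.*
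- Rue, H., Martino, S. and Chopin, N. (2009). Approximate Bayesian inference for latent Gaussian models by using integrated nested Laplace approximations. *JRSS B*.
- Schmidt, M., Le Roux, N. and Bach, F. (2011). Convergence rates of inexact proximal-gradient methods for convex optimization. *NeurIPS*.
- Tropp, J. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*
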